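\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{defn}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\nul}{\operatorname{null}}

\title{The growth rate of the number of embeddings\\ of minimally rigid graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For generic edge lengths, a minimally rigid graph has finitely many embeddings in $\CC^d$ modulo rigid motions. The largest possible number grows exponentially with the number $n$ of vertices. The base $\gamma_d$ of this exponential was not known for any $d\ge2$; in the plane, the best bounds were $2.599\le\gamma_2\le3.465$.

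We prove that $\gamma_2=3$: every Laman graph has at most $2\cdot3^{n-3}$ embeddings, and some have $3^{n-o(n)}$. In every dimension we show that $\gamma_d\ge2^{1-d}\binom{2d}{d}$, and that this is sharp up to a factor $1+O(\log d/d)$. We also improve the best upper bounds for each $d\ge3$ and on all spheres. In particular $5.055\le\gamma_3\le6.148$.
\end{abstract}

\section{Introduction}

Rigidity theory asks how far the distances along the edges of a graph determine the positions of its vertices. In kinematics, molecular conformation and sensor localization, these distances often leave finitely many possibilities, and one needs to know how many.

Let $G=(V,E)$ be a graph with $n>d\ge2$ vertices, and let $q(x)=x\cdot x$ be the standard quadratic form on $\CC^d$. An \emph{embedding} with squared edge lengths $\lambda$ is a solution of the \emph{edge equations}
\[
q(p_u-p_v)=\lambda_{uv},\qquad uv\in E,
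\]
taken modulo translations and rotations. Mirror images are counted separately. The graph is \emph{minimally rigid} if, for generic $\lambda\in\CC^E$, the number $c_d(G)$ of embeddings is finite and positive. This number bounds the number of real embeddings. The analogous number on the complex sphere $S^d$ is denoted by $c_d^\circ(G)$, and $c_d(G)\le c_d^\circ(G)$ by \cite{DG}.

Minimally rigid graphs satisfy Maxwell's count: $|E|=dn-\binom{d+1}2$, and any $m\ge d$ vertices span at most $dm-\binom{d+1}2$ edges. They are called \emph{Laman graphs} for $d=2$ and \emph{Geiringer graphs} for $d=3$. Let $M_d(n)$ be the maximum of $c_d(G)$ over those with $n$ vertices. The problem is to find
\[
\gamma_d=\lim_{n\to\infty}M_d(n)^{1/n};
\]
the limit exists by Lemma~\ref{lem:pin}.

B\'ezout's theorem gives $\gamma_d\le2^d$, and the determinantal bound of Borcea and Streinu \cite{BS} has the same base. Bartzos, Emiris and Schicho \cite{BES} expressed the multihomogeneous B\'ezout bound as a number of orientations. By an elimination process on these orientations, Bartzos, Emiris and Vidunas \cite{BEV} obtained $\gamma_2\le3.7764$ and $\gamma_3\le6.84$. Bartzos, Emiris and Tzamos \cite{BET} refined the process and reached $\gamma_d\le\bigl(2\binom{2d}d\bigr)^{1/2}$, which is the best previous bound known to us. These bounds also hold on spheres. In the plane, $c_2(G)$ can be computed by a recursion \cite{CGG}, and it is bounded by an evaluation of the Tutte polynomial \cite{CDG}.

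Lower bounds have come from gluing copies of small graphs found by computer. This gives $\gamma_2\ge2.5997$ \cite{Gr} and $\gamma_3\ge3.068$ \cite{GKT}; the latter computation is taken further in \cite{Gr}.

\begin{table}[ht]
\centering
\caption{Bounds on the base $\gamma_d$.}\label{tab}
\smallskip
\begin{tabular}{l|llllll}\hline
$d$ & 2&3&4&5&6&7\\\hline
lower, this paper & 3&5.055&8.75&15.75&28.87&53.62\\
upper, this paper & 3&6.148&11.30&20.55&37.93&70.80\\
upper, \cite{BET} & 3.465&6.325&11.84&22.45&42.99&82.85\\
upper, \cite{BEV} & 3.777&6.840&12.69&23.90&45.54&87.47\\
B\'ezout &4&8&16&32&64&128\\\hline
\end{tabular}
\end{table}

\paragraph{Our contribution.}
We determine the growth rate in the plane: $M_2(n)\le2\cdot3^{n-3}$ and $\gamma_2=3$ (Theorem~\ref{thm:plane}). For general $d$, put
\[
b_j=2^{-j}\binom{2j}{j}=\prod_{i=1}^j\frac{2i-1}{i},\qquad \rho_d=2b_d .
\]
Theorems~\ref{thm:explicit}, \ref{thm:asym} and~\ref{thm:lower} give
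\[
\rho_d\le\gamma_d\le\min\bigl\{1.37,\ (5d)^{3/(4d)}\bigr\}\,\rho_d ,
\]
so $\gamma_d\sim2^{d+1}/\sqrt{\pi d}$ as $d\to\infty$. The same bounds hold on spheres, and on $S^2$ we obtain the upper bound $O(3.42^n)$ (Theorem~\ref{thm:sphere}). Table~\ref{tab} lists the first values.

Since $\rho_2=3$, it is natural to expect $\gamma_d=\rho_d$ in general. We disprove this for $d=3$ (Theorem~\ref{thm:three}). On the way we prove that the multihomogeneous B\'ezout bound is exact for planar Geiringer graphs, as the computations of \cite{BES} suggested. We do not determine $\gamma_d$ exactly for any $d\ge3$.

\paragraph{Organization.}
Section~\ref{sec:pre} recalls the orientation bound and introduces pinned systems. Section~\ref{sec:laman} settles the planar case. Section~\ref{sec:upper} contains the upper bounds in higher dimensions and on spheres, and Section~\ref{sec:lower} the lower bounds. Section~\ref{sec:conc} lists open questions.

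\section{Edge orientations and pinned systems}\label{sec:pre}

This section provides two tools: orientations for upper bounds, and pinned systems for lower bounds.

\begin{defn}
An \emph{instance} $(G,a)$ is a loopless multigraph with a function $a\colon V\to\mathbb Z_{\ge0}$. An orientation is \emph{valid} if every vertex $v$ has outdegree $a_v$, and $B(G,a)$ is the number of valid orientations. The instance is \emph{Eulerian} if $\deg v=2a_v$ for all $v$.
\end{defn}

Thus $B(G,a)$ is the coefficient of $\prod_vh_v^{a_v}$ in $\prod_{uv\in E}(h_u+h_v)$. If it is positive, then $\sum_v(2a_v-\deg v)=0$. Hence the instance is Eulerian or has a vertex with $\deg v<2a_v$.

In an Eulerian instance, pair the edges at each vertex independently and uniformly at random. This splits $E$ into some number $\ell$ of closed trails. A vertex has $(2a_v-1)!!$ pairings, and in a given valid orientation $a_v!$ of them match incoming with outgoing edges. Double counting gives the classical identity (see \cite{Sch,LV})
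\begin{equation}\label{eq:pair}
B(G,a)=\EE\bigl[2^{\ell}\bigr]\prod_vb_{a_v}.
\end{equation}

We compactify $\CC^d$ as follows. Write points of $\CC^{d+2}$ as $X=(X_0,x,X_{d+1})$, and set
\begin{equation}\label{eq:Q}
\langle X,Y\rangle=X_0Y_{d+1}+X_{d+1}Y_0-2\,x\cdot y,\qquad Q=\{\langle X,X\rangle=0\}\subset\PP^{d+1}.
\end{equation}
The map $x\mapsto(1,x,q(x))$ identifies $\CC^d$ with $Q\setminus\{X_0=0\}$, and an edge equation becomes $\langle X,Y\rangle=\lambda X_0Y_0$.

Given a minimally rigid graph, choose vertices $v_1,\dots,v_d$. Its \emph{standard instance} has $a_{v_i}=i-1$, and $a_v=d$ for all other vertices. A solution of a square system is \emph{regular} if the Jacobian there is invertible. We use the bound of \cite{BES} in a form that needs no clique.

\begin{theorem}[\cite{BES}]\label{thm:bez}
The standard instance satisfies $c_d(G),\,c_d^\circ(G)\le2^nB(G,a)$.
\end{theorem}

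\begin{proof}
Require coordinates $i,\dots,d$ of $v_i$ to vanish, where coordinates on the sphere are numbered $0,\dots,d$. For generic lengths every embedding has such a representative, and the resulting square system has only regular solutions (see \cite{DG}). In $(\PP^{d+1})^n$ it consists of one quadric per vertex, one bilinear equation per edge, and $d+1-i$ linear equations at $v_i$. Its multihomogeneous B\'ezout number is $2^nB(G,a)$.
\end{proof}

\begin{defn}
Fix any linear coordinates on $\CC^d$. A \emph{pinned system} on $n$ vertices is a system of $dn$ equations in $p\in(\CC^d)^n$, each of which is an edge equation or a \emph{pin} $p_{u,k}=c$. The right-hand sides need not be generic.
\end{defn}

\begin{lemma}\label{lem:pin}
The limit $\gamma_d$ exists, and a pinned system on $n$ vertices has at most $\gamma_d^n$ regular solutions.
\end{lemma}

\begin{proof}
Suppose there are $R\ge1$ regular solutions. Choose $w_k$ so that $x\cdot w_k$ is the $k$th coordinate of $x$. Replace each pin by $p_{u,k}-q(p_u)/(2s)=c$. For large $s$ the $R$ regular solutions persist, and the new equation is an edge equation between $u$ and a new vertex fixed at $sw_k$. They still persist when the $d$ new points and all right-hand sides are perturbed to be generic.

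Now join the new vertices by a clique. The resulting graph has $d(n+d)-\binom{d+1}2$ edges and is realizable with generic lengths, so it is minimally rigid. No nontrivial rigid motion fixes $d$ generic points. Hence $M_d(n+d)\ge R$.

Apply this to disjoint copies of the system, padded with fully pinned vertices. We get $M_d(m+d)\ge R^{\lfloor m/n\rfloor}$, so $\liminf_m M_d(m)^{1/m}\ge R^{1/n}$. The Euclidean system in the proof of Theorem~\ref{thm:bez} is pinned and has at least $c_d(G)$ regular solutions. Therefore the lower limit is at least $\sup_nM_d(n)^{1/n}$, and both claims follow.
\end{proof}

\section{The number of embeddings of Laman graphs}\label{sec:laman}

In the plane we replace orientations by decompositions into two trees. We bound their number by eliminating vertices, and then construct graphs that attain the resulting base. As in \cite{CGG}, we use coordinates in which $q(x,y)=xy$.

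\subsection{Decompositions into two trees}

For a multigraph $H$, let $\tau(H)$ be the number of spanning trees whose complement is also a spanning tree.

\begin{proposition}\label{prop:tau}
If $e$ is an edge of a Laman graph $G$, then $c_2(G)\le\tau(G/e)$.
\end{proposition}

\begin{proof}
Fix the two ends of $e$ and put $m=n-2$. For each of the other $2m$ edges $f=uv$, let $\xi_f=x_u-x_v$ and $\eta_f=y_u-y_v$. This defines affine maps $\xi,\eta\colon\CC^m\to\CC^{2m}$. Their linear part is the reduced incidence matrix of $G/e$, so they are injective. For generic $\lambda$, the embeddings are the solutions of $\xi_f(x)=\lambda_f/\eta_f(y)$, and all of them are regular.

Let $\mathcal X,\mathcal Y\subset(\PP^1)^{2m}$ be the closures of the images of $\xi$ and of $(\lambda_f/\eta_f)_f$. The embeddings give distinct transversal points of $\mathcal X\cap\mathcal Y$. These persist when $\mathcal Y$ is moved by an element of $PGL_2(\CC)^{2m}$ close to the identity. The group acts transitively, so a general translate of $\mathcal Y$ meets $\mathcal X$ in exactly $\mathcal X\cdot\mathcal Y$ points \cite{Kl}. Hence $c_2(G)\le\mathcal X\cdot\mathcal Y$.

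For a set $T$ of $m$ edges, let $\deg_T$ be the degree of the projection to $(\PP^1)^T$. By the K\"unneth formula,
\[
\mathcal X\cdot\mathcal Y=\sum_T\deg_T\mathcal X\cdot\deg_{T^c}\mathcal Y .
\]
The affine map $(\xi_f)_{f\in T}$ is bijective if $T$ is a spanning tree of $G/e$, and is not dominant otherwise. So $\deg_T\mathcal X$ is $1$ or $0$ accordingly, and the same holds for $\mathcal Y$. The sum is $\tau(G/e)$.
\end{proof}

The multidegrees used here are those of Ardila and Boocher \cite{AB}. The description of embeddings as an intersection of a linear space with a reciprocal one also underlies \cite{CGG,CDG}.

\subsection{Iterative elimination}

The next proof uses the inverse Henneberg steps. For vertex-deleted $4$-regular graphs, $\tau$ is, up to normalization, the Martin invariant, which satisfies a similar recursion \cite{PY}.

\begin{lemma}\label{lem:tau}
A multigraph $H$ with $m\ge2$ vertices has $\tau(H)\le2\cdot3^{m-2}$.
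\end{lemma}

\begin{proof}
The case $m=2$ is clear. Let $m\ge3$ and $\tau(H)>0$. Then $H$ has $2m-2$ edges, so some vertex $v$ has degree $2$ or $3$. If the degree is $2$, then $\tau(H)=2\tau(H-v)$.

If the degree is $3$, one tree contains two edges $vu,vw$, and $v$ is a leaf of the other. Delete $v$ and put a new edge $uw$ in the first tree. This gives a decomposition of $H-v+uw$, from which the original one can be recovered. There are three choices for the pair of edges, and induction completes the proof.
\end{proof}

\subsection{The optimal base for Laman graphs}

We now show that the base $3$ is attained. Setting all lengths to zero makes the edge equations factor, and a small proportion of pins makes the solutions regular.

\begin{theorem}\label{thm:plane}
A Laman graph with $n\ge3$ vertices has at most $2\cdot3^{n-3}$ embeddings in $\CC^2$. Moreover $M_2(n)=3^{n-o(n)}$, that is, $\gamma_2=3$.
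\end{theorem}

\begin{proof}
The upper bound follows from Proposition~\ref{prop:tau} and Lemma~\ref{lem:tau}.

For the lower bound, let $k$ be large and let $G$ be a $4$-regular graph of girth at least $2k$, with $n$ vertices. By \eqref{eq:pair} it has at least $(3/2)^n$ Eulerian orientations. At every vertex color one outgoing edge red and the other blue. This gives at least $3^n$ colored orientations.

Fix one of them. The red cycles are disjoint, so deleting at most $n/k$ red edges leaves a spanning forest directed towards its roots. Choose a residue class of depths modulo $k$ that contains at most $n/k$ vertices, and delete the red edges leaving these vertices. Every red tree now has height less than $k$. By the girth condition, no edge outside such a tree joins two of its vertices. Do the same for blue.

Let $D$ be the set of deleted edges, recorded with colors and directions. Since $|D|\le4n/k$, there are $e^{O(n\log k/k)}$ possibilities for $D$. So one set $D$ arises from at least $3^ne^{-O(n\log k/k)}$ colored orientations. For this $D$, choose distinct numbers $z_u$ and consider the pinned system
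\begin{align*}
(x_u-x_v)(y_u-y_v)&=0&&\text{for each edge $uv$ outside $D$},\\
x_u&=z_u&&\text{for the tail $u$ of each red edge of $D$},\\
y_u&=z_u&&\text{for the tail $u$ of each blue edge of $D$}.
\end{align*}
Each of these colored orientations gives a solution: set $x_v=z_u$, where $u$ is the root of the red tree of $v$, and define $y_v$ from the blue forest in the same way.

On a remaining red edge we have $x_u=x_v$ and $y_u\ne y_v$, and on a blue edge the reverse. So the solution determines the colors, and then the directions, since edges point towards roots. Up to nonzero row factors, the Jacobian is that of the equations $x_u=x_v$ on the red forest, $y_u=y_v$ on the blue forest, and the pins. It is therefore invertible. Lemma~\ref{lem:pin} gives $\gamma_2\ge3e^{-O(\log k/k)}$, and we let $k\to\infty$.
\end{proof}

\section{Upper bounds for Geiringer graphs, higher dimensions and spheres}\label{sec:upper}

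Here we estimate the number of orientations in Theorem~\ref{thm:bez}. As in \cite{BEV,BET}, we compare it with a multiplicative weight along an elimination process. We treat $d\ge3$ first, then $S^2$, and finally large $d$.

In a valid orientation, exactly $\sum_{v\in X}a_v-|E(X)|$ edges leave a vertex set $X$. Reachability and strong components therefore do not depend on the valid orientation. Call an instance with $B>0$ \emph{rooted} if some vertex is reachable from all vertices, and \emph{strong} if every vertex is. Connected Eulerian instances are strong.

The standard instance is rooted. Indeed, let $X$ be a nonempty set that avoids $v_1$. If $|X|\ge d$, then $\sum_Xa_v\ge d|X|-\binom d2>|E(X)|$ by Maxwell's count. If $|X|<d$, then $\sum_Xa_v\ge1+\dots+|X|>|E(X)|$. In both cases an edge leaves $X$.

Given numbers $r_j\ge1$, define the weight
\[
W(a)=\prod_vr_1r_2\cdots r_{a_v}.
\]

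\begin{lemma}\label{lem:strong}
Suppose $r_j\ge\kappa\ge1$ for all $j\ge2$. Let $(G,a)$ be rooted, and let $(G_i,a^i)$ be its strong components that have an edge, with their internal outdegrees. Then $B(G,a)=\prod_iB(G_i,a^i)$ and $\prod_i\bigl(\kappa W(a^i)\bigr)\le\kappa W(a)$.
\end{lemma}

\begin{proof}
Edges between strong components have forced directions. All $G_i$ but at most one have an outgoing edge. Its tail $v$ satisfies $a_v>a_v^i\ge1$, and so contributes an extra factor $r_{a_v}\ge\kappa$ to $W(a)$.
\end{proof}

\subsection{Eliminating edges along a trail}

Let $d\ge3$, $\kappa=3/2$ and $\theta=(4/3)^{1/3}$. Take numbers $\theta=t_1=t_2\ge t_3\ge\dots\ge t_d\ge1$, and put
\[
r_j=\frac{2j-1}{j}\,t_j,\qquad s_k=\min_{j\le k}\bigl(1+(2j-1)(t_j-1)\bigr).
\]
Then $1\le s_k\le\theta$, and $r_j\ge\kappa\theta$ for $j\ge2$. We assume that
\begin{equation}\label{eq:cond}
t_k^2s_k\ge\frac{2k}{2k-1}\quad(2\le k<d),\qquad t_dt_{d-1}s_d\ge\frac{2d}{2d-1}.
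\end{equation}

\begin{proposition}\label{prop:trail}
Let $G$ be a simple graph with no $2d$-regular subgraph. If $(G,a)$ is rooted and $a\le d$, then $B(G,a)\le\kappa W(a)$.
\end{proposition}

\begin{proof}
Write $\Phi=B/(\kappa W)$. A \emph{$(u,v)$-instance} is a connected instance with $\deg u=2a_u-1$, $\deg v=2a_v+1$, and $\deg w=2a_w$ for all other $w$. We prove two claims together, by induction on the number of edges.
\begin{enumerate}
\item[(i)] A rooted instance has $\Phi\le1$.
\item[(ii)] A $(u,v)$-instance with $a\le k\le d$ has $\Phi\le1/s_k$. If $u$ and $v$ are not adjacent, then $\Phi\le1/(s_kt_{a_u})$.
\end{enumerate}
Let $\mathbf 1_u$ be the indicator function of $u$. Counting orientations with a marked edge leaving $u$ gives, for $j=a_u\ge1$,
\begin{equation}\label{eq:step}
\Phi(G,a)=\frac1{(2j-1)t_j}\sum_{uw\in E}\Phi(G-uw,\,a-\mathbf 1_u).
\end{equation}

For (ii), suppose first that some edge $uw$ is a bridge. By parity it separates $u$ from $v$, and it leaves $u$ in every valid orientation. Deleting it leaves two connected instances, with values $\Phi_1$ and $\Phi_2$, and $\Phi=\kappa\Phi_1\Phi_2/r_j$. The first contains $u$ and is Eulerian, so $\Phi_1\le1$. If $j=1$, it is a single vertex and $\Phi_1=1/\kappa$. For every $j$ we obtain $\Phi\le\Phi_2/\theta$. The second instance is Eulerian if $w=v$, and is a $(w,v)$-instance otherwise. Both bounds follow, because $\theta\ge s_k$ and $\theta\ge t_j$.

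If there is no bridge at $u$, use \eqref{eq:step}, which has $2j-1$ terms. A term with $w\ne v$ is a $(w,v)$-instance and is at most $1/s_k$. This gives the second bound. At most one term has $w=v$; it is Eulerian and is at most $1$. The first bound now follows from $2j-2+s_k\le(2j-1)t_j$.

For (i), Lemma~\ref{lem:strong} lets us assume that the instance is strong and has an edge. If some $u$ has $\deg u<2a_u$, then every nonzero term of \eqref{eq:step} is rooted at $u$, and $\Phi\le1$.

Otherwise the instance is Eulerian. Let $k=\max_v a_v$. If $k=1$, then $G$ is a cycle and $B=2=\kappa\theta^3\le\kappa W$. If $k\ge2$, choose an edge $uv$ with $a_v=k$. When $k=d$ we can also require $a_u<d$, since $G$ is connected and not $2d$-regular. Reversing all edges shows that $B(G,a)=2B(G-uv,a-\mathbf 1_v)$. As $G$ has no bridge, the latter is a $(u,v)$-instance, and $u,v$ are not adjacent in it. By (ii) and \eqref{eq:cond}, we get $\Phi\le2/(r_ks_kt_{a_u})\le1$.
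\end{proof}

\begin{theorem}\label{thm:explicit}
A Geiringer graph has at most $\frac32\cdot6.148^n$ embeddings in $\CC^3$ or $S^3$. For $d\ge4$, a minimally rigid graph has at most $\frac32(1.37\rho_d)^n$ embeddings in $\CC^d$ or $S^d$.
\end{theorem}

\begin{proof}
Maxwell's count excludes $2d$-regular subgraphs. So Theorem~\ref{thm:bez} and Proposition~\ref{prop:trail} give the bound $\frac32(\rho_dt_1\cdots t_d)^n$. Condition \eqref{eq:cond} is an equality for $k=2$. For $d=3$ take $t_3=1.015$. Then $s_3=1.075$, $t_3\theta s_3>6/5$ and $5\theta^2t_3<6.148$.

For $d\ge4$ take $t_3=1.045$, $t_4=1.02$, and $t_k=4k^2/(4k^2-1)$ for $k\ge5$. Then $s_3=s_4=\theta$, $t_3^2\theta>6/5$ and $t_4^2\theta>8/7$. For $k\ge5$ we have $s_k=(2k+2)/(2k+1)$ and
\[
t_k^2s_k\,\frac{2k-1}{2k}=\frac{1-(2k+1)^{-2}}{1-(2k)^{-2}}>1.
\]
Finally $\prod_kt_k\le\theta^2t_3t_4e^{1/18}<1.37$. The finite products give the entries of Table~\ref{tab}.
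\end{proof}

\subsection{Laman graphs on the sphere}

Proposition~\ref{prop:tau} is special to the plane. On $S^2$ we eliminate vertices by joining their neighbors, and we charge for the redundant edges that this creates.

Let $\nul(G)$ be $|E|$ minus the rank of $G$ in the generic planar rigidity matroid. We use two standard facts \cite{GSS}. A circuit other than a pair of parallel edges has minimum degree at least $3$ and remains rigid after an edge is deleted. The union of two rigid graphs that share an edge is rigid.

\begin{theorem}\label{thm:sphere}
A Laman graph has at most $\frac32\cdot3.42^n$ embeddings in $S^2$.
\end{theorem}

\begin{proof}
Let $\alpha=1.71$, $r_1=\sigma=1.21$ and $r_2=\kappa=\alpha/\sigma$. Laman graphs have nullity $0$. By Theorem~\ref{thm:bez}, it suffices to prove
\[
B(G,a)\le\kappa W(a)\sigma^{\nul(G)}
\]
for all rooted instances with $a\le2$. We use induction on the number of vertices. The nullities of the strong components sum to at most $\nul(G)$, so by Lemma~\ref{lem:strong} we may assume that the instance is strong. With two vertices, $B$ is $2$, $3$ or $6$, and the bound is $\alpha\sigma^2$, $\alpha^2\sigma^2$ or $\alpha^3\sigma^2$ respectively. Assume there are at least three vertices.

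If possible, choose $v$ with $(\deg v,a_v)=(2,1)$ or $(3,2)$. Otherwise the instance is $4$-regular and Eulerian. An end block with $m$ vertices then has at least $2m-1$ edges, so it contains a circuit. In that case let $v$ be a vertex of this circuit that is not a cut vertex.

Put $\delta=\nul(G)-\nul(G-v)$. Call a pair of distinct neighbors of $v$ \emph{free} if adding it to $G-v$ raises the rank. Three observations will be used:
\begin{itemize}
\item $\delta$ is at least $\deg v$ minus the number of distinct neighbors of $v$;
\item $\delta\ge1$ if $\deg v=4$, by the choice of $v$;
\item $\delta\ge\deg v-2$ if no pair is free.
\end{itemize}

The table below expands the coefficient of $h_v^{a_v}$ in $\prod_{vx\in E}(h_v+h_x)$. Each term defines an instance on $V\setminus\{v\}$: a factor $h_x+h_y$ adds an edge $xy$, and a factor $h_x$ lowers $a_x$ by one. If $\deg v\le3$, such an instance has $B=0$ or is rooted, since in any valid orientation of $G$ all other vertices reach the unique in-neighbor of $v$ within $G-v$. If $\deg v=4$, it is connected and Eulerian.

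The \emph{cost} of a term is its numerical coefficient times the factor by which $W\sigma^{\nul}$ changes, leaving out the weight of the eliminated vertex. We need total cost at most $\sigma$ in the first two rows, and at most $\alpha$ in the others.
\[
\begin{array}{l|l|l}
\text{neighbors}&\text{coefficient}&\text{total cost at most}\\\hline
x,y&h_x+h_y&\sigma\\
x,x&2h_x&2/\alpha<1.17\\
x,y,z&\frac12\sum_{\text{3 pairs}}(h_x+h_y)&\frac12+\sigma=\alpha\\
x,x,y&(h_x+h_y)+h_x&1+\sigma^{-2}<1.69\\
x,x,x&3h_x&3/(\alpha\sigma)<1.45\\
x,y,z,w&\frac12\sum_{\text{3 pairings}}(h_x+h_y)(h_z+h_w)&\frac12+\sigma=\alpha\\
x,x,y,y&(h_x+h_y)^2+2h_xh_y&1+2/\alpha^2<1.69\\
x,x,x,y&3h_x(h_x+h_y)&3/(\alpha\sigma)<1.45\\
x,x,y,z&(h_x+h_y)(h_x+h_z)+h_x(h_y+h_z)&1+\sigma/\alpha<1.708
\end{array}
\]
In rows 2 and 5 we have $a_x=2$, since otherwise no edge would leave $\{v,x\}$. The costs then follow from the three observations, with two exceptions. In each exception we eliminate both $v$ and $x$, so we need cost at most $\alpha^2>2.92$.

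The first exception is row 8 when $xy$ is not free. As $x$ has degree $1$ in $G-v$, the pair $xy$ is then an edge. Eliminating $v$ and $x$ gives $6h_y$. This is a connected Eulerian instance, of cost at most $6/(\alpha\sigma)<2.9$.

The second exception is row 9 when $\delta=1$ and neither $xy$ nor $xz$ is free. Then $yz$ is free. If $xy$ were not an edge, some rigid subgraph of $G-v$ would contain $y$ and both edges at $x$. It would share an edge with a rigid subgraph containing $x$ and $z$, so $yz$ would not be free. Hence $xy$ is an edge, and likewise $xz$. The graph $G-v-x$ is connected, since otherwise $y$ and $z$ would be two cut vertices in the end block of $v$. Eliminating $v$ and $x$ gives $2(h_y+h_z)^2+2h_yh_z$. Both instances are connected and Eulerian, and the cost is at most $2+2\sigma/\alpha^2<2.83$.
\end{proof}

\subsection{Asymptotics in the dimension}

For large $d$ we weight each orientation by its number of spanning forests. The idea comes from the last-exit trees in the BEST theorem on Euler tours. The corresponding question for Eulerian orientations of regular graphs is whether Pauling's estimate $b_d^n$ is asymptotically accurate; see \cite{HIMZ}, and \cite[App.~E.3]{Li} and \cite{SVY} for recent work.

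For an orientation $O$ and a set $Z\subseteq V$, let $F_Z(O)$ be the number of ways to select one outgoing edge at every vertex outside $Z$ without forming a cycle.

\begin{lemma}\label{lem:forest}
Every instance satisfies
\[
\sum_{O\text{ valid}}F_Z(O)\le\prod_{v\notin Z}a_vb_{a_v}\prod_{v\in Z}2^{a_v}.
\]
\end{lemma}

\begin{proof}
We use induction on the number of edges. We may assume that there is an edge and that the left side is positive. Choose $v$ with $\deg v<2a_v$ if possible. Otherwise the instance is Eulerian, and following selected edges leads to a non-isolated vertex $v\in Z$. Put $j=a_v\ge1$.

If $v\notin Z$ and $j=1$, then $v$ has degree $1$, and deleting it changes neither side. In the other cases, mark an unselected edge leaving $v$, delete it, and lower $a_v$. If $v\in Z$, there are $j$ ways to mark and at most $2j$ edges at $v$. The factor of $v$ in the resulting bound is at most $\frac{2j}j2^{j-1}=2^j$. If $v\notin Z$, there are $j-1$ ways to mark and at most $2j-1$ edges. The factor is at most $\frac{2j-1}{j-1}(j-1)b_{j-1}=jb_j$.
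\end{proof}

\begin{theorem}\label{thm:asym}
For fixed $d\ge2$, a minimally rigid graph has $O\bigl(((5d)^{3/(4d)}\rho_d)^n\bigr)$ embeddings in $\CC^d$ or $S^d$.
\end{theorem}

\begin{proof}
Take the standard instance, and put $Z_0=\{v_1,\dots,v_d\}$ and $m=n-d$. Let $P_O$ be $1/d$ times the adjacency matrix of $O$ on $V\setminus Z_0$. By the matrix-tree theorem, the numbers $F_Z(O)$ with $Z\supseteq Z_0$ are the principal minors of $d(I-P_O)$. Summing Lemma~\ref{lem:forest} with weights $(d\varepsilon)^{|Z\setminus Z_0|}$, where $\varepsilon>0$, gives
\begin{equation}\label{eq:detsum}
\sum_O\det\bigl((1+\varepsilon)I-P_O\bigr)\le2^{\binom d2}(b_d+2^d\varepsilon)^m.
\end{equation}

Let $\zeta_i$ be the eigenvalues of $P_O$, and let $x_i=\operatorname{Re}\zeta_i\in[-1,1]$. Since $G$ is simple, $\sum\zeta_i=\sum\zeta_i^2=0$. By Schur's inequality, $\sum|\zeta_i|^2$ is at most the sum of the squared entries, which is at most $m/d$. Hence $\sum x_i=0$ and $\sum x_i^2\le m/(2d)$.

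Put $z=1/(1+\varepsilon)$. The power series of the logarithm gives $\log(1-zx)\ge-zx+x^2\log(1-z)$ for $|x|\le1$. So each determinant in \eqref{eq:detsum} is at least
\[
\prod_i(1+\varepsilon-x_i)\ge(1+\varepsilon)^m(1-z)^{m/(2d)}\ge\varepsilon^{m/(2d)}.
\]
Take $\varepsilon=1/(4d^{3/2})$. Since $b_d\ge2^d/(2\sqrt d)$, we have $b_d+2^d\varepsilon\le e^{1/(2d)}b_d$. Therefore
\[
B(G,a)\le2^{\binom d2}\bigl((4e\,d^{3/2})^{1/(2d)}b_d\bigr)^m.
\]
As $4e<5^{3/2}$, Theorem~\ref{thm:bez} completes the proof.
\end{proof}

\section{Lower bounds in every dimension}\label{sec:lower}

For $d\ge3$ the form $q$ does not factor, so we count solutions by integration. Let $\varphi$ be a probability density on $\CC$. Let $f=(f_e)$ be the squared edge lengths of a pinned system on $n$ vertices, as functions of the unpinned coordinates. The area formula and Lemma~\ref{lem:pin} give
\begin{equation}\label{eq:area}
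\int|\det Df|^2\prod_e\varphi(f_e)\le\gamma_d^n .
\end{equation}
The determinant is a sum over orientations. We first show that averaging over bipartite graphs prevents serious cancellation in this sum. We then find a distribution of vertex positions under which an orientation contributes almost $2$ per vertex.

\subsection{Averaging over matchings}

Let $R=[A\mid A']$ be an $N\times N$ matrix whose columns are split into two blocks. Define
\[
D(R)=\sum_S|\det A_S|^2\,|\det A'_{S^c}|^2,
\]
where $S$ runs over the sets of rows for which the submatrix $A_S$ is square. Let $\Delta_k(R)$ be the largest absolute value of a minor of $R$ of order at least $N-k$. The use of exterior powers in the next proof is borrowed from Hall, Puder and Sawin \cite{HPS}.

\begin{lemma}\label{lem:avg}
Suppose that $N\ge2$, that all entries have absolute value at most $L$, and that the rows are divided into $T$ classes. Let $\pi$ be a uniformly random permutation of the rows that preserves each class. Then, for a constant $C=C(L,T)$,
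\[
\EE\,D([A\mid\pi A'])\le N^C\,\EE\,\Delta_{2T}([A\mid\pi A'])^2 .
\]
\end{lemma}

\begin{proof}
Let the classes have sizes $N_t$. Let $\alpha$ and $\beta$ be the exterior products of the columns of $A$ and of $A'$. For $k=(k_1,\dots,k_T)$, let $\alpha_k,\beta_k$ be their components in $\bigotimes_t\bigwedge^{k_t}\CC^{N_t}$. Put $\bar k=(N_t-k_t)_t$ and $n_k=\prod_t\binom{N_t}{k_t}$. The image of a set of rows under $\pi$ is uniform among the sets with the same number of rows in each class. Hence
\begin{equation}\label{eq:diag}
\EE\,D([A\mid\pi A'])=\sum_k\|\alpha_k\|^2\|\beta_{\bar k}\|^2/n_k .
\end{equation}

Add one zero row to each class. Let $\tilde\pi$ be a uniform class-preserving permutation of the $N+T$ rows, and let $\tilde R=[A\mid\tilde\pi A'\mid U]$, where the columns of $U$ are the indicators of the enlarged classes. Let $V_t\subset\CC^{N_t+1}$ consist of the vectors with sum zero, and let $P$ be the orthogonal projection onto $\bigoplus_tV_t$. With $\Lambda=\prod_t(N_t+1)$ we have
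\[
|\det\tilde R|^2=\Lambda\,\|P\alpha\wedge\tilde\pi P\beta\|^2 .
\]

The exterior powers of $V_t$ are the hook representations of the symmetric group. So the spaces $\bigotimes_t\bigwedge^{k_t}V_t$ are irreducible, pairwise non-isomorphic representations of $\prod_tS_{N_t+1}$, of dimensions $n_k$. The exterior product pairs the spaces indexed by $k$ and $\bar k$ isometrically. Schur orthogonality gives
\[
\EE|\det\tilde R|^2=\Lambda\sum_k\|P\alpha_k\|^2\|P\beta_{\bar k}\|^2/n_k .
\]
On $\CC^{N_t}$ the singular values of $P$ are $1,\dots,1,(N_t+1)^{-1/2}$. Thus $\|P\alpha_k\|^2\ge\|\alpha_k\|^2/\Lambda$, and likewise for $\beta$. It follows that \eqref{eq:diag} is at most $\Lambda\,\EE|\det\tilde R|^2$.

Removing the added rows from the cycles of $\tilde\pi$ gives a uniform $\pi$. Outside $U$ and at most $2T$ rows, $\tilde R$ agrees with $[A\mid\pi A']$. Laplace expansion along these columns and rows gives $|\det\tilde R|\le N^{O(1)}\Delta_{2T}([A\mid\pi A'])$, which proves the lemma.
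\end{proof}

\subsection{A stationary distribution of vertices}

A point of $\CC^d$ is determined, up to two choices, by its distances to $d$ given points. We need a distribution that this construction almost preserves, in a discrete form. Let $C_i$ be finitely many disjoint polydiscs in $\CC^d$, called \emph{cells}, with centers $z_i$. For $\jj=(j_1,\dots,j_d)$ put
\[
\varphi_{ij}=\inf_{x\in C_i,\ y\in C_j}\varphi(q(x-y)),\qquad
g(i,\jj)=\vol(C_i)\,\bigl|\det\bigl(2(z_i-z_{j_k})\bigr)_{k\le d}\bigr|^2\prod_{k=1}^d\varphi_{ij_k}.
\]

\begin{lemma}\label{lem:stat}
For every $\varepsilon\in(0,1)$ there are a Gaussian density $\varphi$, cells $C_i$, probability vectors $(\mu_i)$ and $(\eta_i)$, and rational numbers $\nu_0(i,\jj),\nu_1(i,\jj)\ge0$ such that:
\begin{enumerate}
\item[(a)] $\nu_0+\nu_1$ is a probability distribution, and its $d+1$ marginals all equal $(\mu_i)$;
\item[(b)] $2\nu_1(i,\jj)\le g(i,\jj)\prod_k\mu_{j_k}$ and $\nu_0(i,\jj)\le\eta_i\prod_k\mu_{j_k}$;
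\item[(c)] the total mass $\varepsilon'$ of $\nu_0$ is less than $\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Zero lengths.} In an orthonormal basis for the form \eqref{eq:Q}, the compact group $SO(d+2,\RR)$ acts transitively on $Q$. Let $\mu$ be the unique invariant probability measure. It gives full mass to $\CC^d$ and has a positive density $m$ there.

Let $y_1,\dots,y_d$ be independent with law $\mu$. Their Gram matrix $(q(y_k-y_l))$ is almost surely invertible, as it is for a regular simplex. Their orthogonal complement is then a projective line that meets $Q$ transversally in two points. A uniformly chosen one of these points has an invariant law, which must be $\mu$. So the equations $q(x-y_k)=0$ almost surely have two regular solutions in $\CC^d$, and a random solution has law $\mu$.

\emph{Small lengths.} Now solve $q(x-y_k)=\lambda_k$, where the $\lambda_k$ are independent with centered Gaussian density $\varphi$ of variance $\delta$. By the area formula, a random solution given $y$ has density
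\[
w(x,y)=\tfrac12\bigl|\det\bigl(2(x-y_k)\bigr)_k\bigr|^2\prod_k\varphi(q(x-y_k)).
\]
Let $m_\delta(x)=\int w(x,y)\,d\mu^{\otimes d}(y)$. By the implicit function theorem, $m_\delta\to m$ weakly as $\delta\to0$. The construction commutes with translations, so
\[
\|m_\delta(\cdot+h)-m_\delta\|_1\le d\,\|m(\cdot+h)-m\|_1 .
\]
Convolution with a narrow bump function therefore changes $m$ and all $m_\delta$ by a uniformly small amount in $L^1$. After this convolution, weak convergence gives pointwise convergence, and hence $L^1$ convergence by Scheff\'e's lemma. Thus $m_\delta\to m$ in $L^1$. Fix $\delta$ with $\int\min(m,m_\delta)>1-\varepsilon$.

\emph{Discretization.} Vitali's theorem gives a sequence of finite families of cells, with diameters tending to $0$, such that almost every point is covered by all but finitely many families. For each family define $\underline w$ on $C_i\times\prod_kC_{j_k}$ by replacing every factor of $w$ with its infimum there, and put $\underline w=0$ elsewhere. Then $\underline w\le w$, and $\underline w\to w$ almost everywhere. By dominated convergence, $\underline m=\int\underline w\,d\mu^{\otimes d}$ tends to $m_\delta$ in $L^1$. Fix a family with $\int\min(m,\underline m)>1-\varepsilon$.

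The cells have total $\mu$-measure less than $1$, so there is a rational probability vector with $\mu_i\ge\mu(C_i)$. Start with the integrals of $\underline w\,dx\,d\mu^{\otimes d}$ over the sets $C_i\times\prod_kC_{j_k}$. For each $i$, if their sum over $\jj$ exceeds $\mu_i$, scale them down to have sum $\mu_i$. The total still exceeds $1-\varepsilon$. Round them down to rational numbers $\nu_1(i,\jj)$ with total $1-\varepsilon'$, where $0<\varepsilon'<\varepsilon$.

These numbers satisfy the first inequality in (b). Also $\sum_i\nu_1(i,\jj)\le\prod_k\mu_{j_k}$, because $\int w\,dx=1$. The remaining requirements are met by
\[
\eta_i=\frac1{\varepsilon'}\Bigl(\mu_i-\sum_{\jj}\nu_1(i,\jj)\Bigr),\qquad
\nu_0(i,\jj)=\eta_i\Bigl(\prod_k\mu_{j_k}-\sum_{i'}\nu_1(i',\jj)\Bigr).\qedhere
\]
\end{proof}

\subsection{A new lower bound on the embedding number}

\begin{theorem}\label{thm:lower}
For every $d\ge2$ we have $\gamma_d\ge\rho_d=2^{1-d}\binom{2d}d$.
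\end{theorem}

\begin{proof}
Fix $\varepsilon$ and the data of Lemma~\ref{lem:stat}. Let $T$ be the square of the number of cells. Let $n$ be a large common multiple of the denominators of $\nu_0$ and $\nu_1$. Implied constants may depend on these data, but not on $n$.

Take $n$ left and $n$ right vertices, each with $2d$ numbered half-edges. A \emph{configuration} consists of:
\begin{itemize}
\item a bijection $\pi$ from left to right half-edges, which defines a $2d$-regular multigraph;
\item a set $Z$ containing $\varepsilon'n$ vertices of each side, which will be pinned;
\item a set $X$ of $d|Z|$ edges, each with a direction, which will be deleted;
\item a cell $i_u$ for every vertex $u$.
\end{itemize}
Let $R$ be the Jacobian of the squared lengths of the edges outside $X$, with respect to the coordinates of the vertices outside $Z$, evaluated at the centers $z_{i_u}$. It is square, and its columns split into a left and a right block. Define
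\[
\omega=\prod_{u\in Z}\eta_{i_u}\prod_{u\notin Z}\vol(C_{i_u})\prod_{uv\notin X}\varphi_{i_ui_v},\qquad
\Sigma=\sum_{\text{configurations}}\omega\,D(R).
\]

\emph{Upper bound on $\Sigma$.} Group together the configurations that have the same $Z$, $X$ and $(i_u)$, and in which each half-edge is matched into the same cell. Within a group $\omega$ is constant. Moreover $R=[A\mid\pi'A']$, where $A$ and $A'$ are fixed and $\pi'$ ranges over all permutations of the rows that preserve the pair (left cell, right cell). By Lemma~\ref{lem:avg},
\[
\Sigma\le n^{O(1)}\sum\omega\,\Delta_{2T}(R)^2.
\]

Fix $\pi$, $Z$, $X$ and a square submatrix $R_{F,J}$ that omits at most $2T$ rows and columns. Fix also the cells of the vertices in $Z$, and of the at most $2T$ other vertices that have a coordinate outside $J$. Pin all coordinates outside $J$ at their central values, and apply \eqref{eq:area} to the edges in $F$.

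The choices of the remaining cells give disjoint polydiscs in $\CC^J$. As $\det Df$ is holomorphic, the mean of $|\det Df|^2$ over each polydisc is at least its central value $|\det R_{F,J}|^2$. The integral over the polydisc is thus at least its volume times $|\det R_{F,J}|^2\prod_{uv\in F}\varphi_{i_ui_v}$. Apart from the $\eta_{i_u}$, this accounts for all but $O(1)$ bounded factors of $\omega$. Now sum over the cells that were fixed, using $\sum_i\eta_i=1$. We obtain
\[
\sum_{(i_u)}\omega\,|\det R_{F,J}|^2=O(\gamma_d^{2n}).
\]
There are $n^{O(1)}$ choices of $(F,J)$. For each $\pi$ there are at most $e^{\psi(\varepsilon)n}$ choices of $(Z,X)$, where the function $\psi$ depends only on $d$ and $\psi(\varepsilon)\to0$ as $\varepsilon\to0$. Hence
\begin{equation}\label{eq:up}
\Sigma\le n^{O(1)}\,(2dn)!\,e^{\psi(\varepsilon)n}\,\gamma_d^{2n}.
\end{equation}

\emph{Lower bound on $\Sigma$.} We exhibit distinct terms of $\Sigma$ by making three choices.
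\begin{enumerate}
\item Declare $d$ half-edges at each vertex to be outgoing. There are $\binom{2d}d^{2n}$ ways.
\item Give each vertex $u$ a label $(s_u,i_u,\jj_u)$ with $s_u\in\{0,1\}$, so that the label $(s,i,\jj)$ occurs exactly $n\nu_s(i,\jj)$ times on each side.
\item Match the $k$th outgoing half-edge of each $u$ with a non-outgoing half-edge on the other side, at a vertex whose cell is $j_{u,k}$.
\end{enumerate}
By (a), the number of matchings in the third step is
\[
\prod_j\bigl((dn\mu_j)!\bigr)^2\ge(dn)!^2\prod_j\mu_j^{2dn\mu_j}=(dn)!^2\prod_u\prod_k\mu_{j_{u,k}},
\]
where the inequality says that a multinomial probability is at most $1$.

Let $Z=\{u:s_u=0\}$, let $X$ consist of the edges directed out of vertices of $Z$, and let $S$ consist of the other edges directed from left to right. The configuration and $S$ determine all three choices. The two minors in the term of $D(R)$ indexed by $S$ are block diagonal, with one $d\times d$ block for each vertex outside $Z$. So this term, multiplied by $\omega$, equals
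\[
\prod_{u\in Z}\eta_{i_u}\prod_{u\notin Z}g(i_u,\jj_u).
\]
By (b), its sum over the matchings is at least $(dn)!^2\,2^{2n(1-\varepsilon')}\prod_u\nu_{s_u}(i_u,\jj_u)$.

The sum of the last product over all labelings is the probability that two independent multinomial vectors both equal their means. By Stirling's formula this is at least $n^{-O(1)}$. Hence
\begin{equation}\label{eq:low}
\Sigma\ge n^{-O(1)}\binom{2d}d^{2n}(dn)!^2\,2^{2n(1-\varepsilon)}.
\end{equation}

Compare \eqref{eq:up} with \eqref{eq:low}, using $(2dn)!\le4^{dn}(dn)!^2$. Letting $n\to\infty$ gives $\gamma_d\ge2^{-\varepsilon}e^{-\psi(\varepsilon)/2}\rho_d$, and we let $\varepsilon\to0$.
\end{proof}

For $d=2$ this is a second proof of the lower bound in Theorem~\ref{thm:plane}.

\subsection{Planar Geiringer graphs}

We finish by showing that Theorem~\ref{thm:lower} is not sharp for $d=3$. Simple triangulations of the sphere are Geiringer graphs \cite{Gl}, and they have at least $2^{n-3}$ embeddings \cite{DNS}. We compute the exact number.

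\begin{proposition}\label{prop:tri}
Let $G$ be a triangulation of the sphere, and take the standard instance in which $v_1v_2v_3$ is a face. Then $c_3(G)=2^{n-3}B(G,a)$.
\end{proposition}

\begin{proof}
Take generic lengths and fix the position of the face. The other edge equations define divisors on $Q^{n-3}$ with intersection number $2^{n-3}B(G,a)$. All finite solutions are regular, so it suffices to show that no solution has a vertex at infinity.

A vertex at infinity is a point $(0,x,c)$ with $q(x)=0$. If it has a finite neighbor, then $x\ne0$, and all its finite neighbors lie in the plane $\{y:2x\cdot y=c\}$. Two adjacent vertices at infinity satisfy $x\cdot x'=0$, and orthogonal isotropic vectors in $\CC^3$ are proportional. So if they have a common finite neighbor, their planes coincide.

Suppose some vertex is at infinity. In the subgraph induced by the finite vertices, let $H$ be the component that contains the fixed face. Choose a face of $H$ that has a vertex of $G$ in its interior. Every edge entering this face from $H$ ends at infinity. Since $H$ is induced, each boundary edge lies in a triangle whose third vertex is inside the face. Thus consecutive entering edges lie in a common triangle, and the whole boundary lies in one plane with isotropic normal.

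On the directions of this plane, $q$ is the square of a linear form. The boundary contains a cycle, because $H$ is not a tree. Along that cycle $\sum\pm\sqrt{\lambda_e}=0$, which contradicts genericity.
\end{proof}

\begin{theorem}\label{thm:three}
We have $\gamma_3\ge5\cdot2^{2/125}>5.055>\rho_3$.
\end{theorem}

\begin{proof}
Let $G$ be the octahedron with each face subdivided by a fine triangular grid. Six vertices have degree $4$, and the others have degree $6$. In the random pairing of \eqref{eq:pair}, each of the $2n-4$ faces is a closed trail with probability at least $5^{-3}$. By Jensen's inequality, $G$ has $\Omega\bigl((\frac52\cdot2^{2/125})^n\bigr)$ Eulerian orientations.

Their outdegrees differ from the function $a$ of Proposition~\ref{prop:tri} by at most $12$ in the $\ell^1$ norm. Suppose an orientation has outdegrees $a'\ne a$. Comparison with a valid orientation yields a directed path from a vertex with $a'_u>a_u$ to one with $a'_v<a_v$. Reversing a shortest such path lowers $\|a'-a\|_1$ by $2$. So at most six reversals turn an Eulerian orientation into a valid one.

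These paths have length $O(\sqrt n)$. Indeed, at every stage the numbers of edges entering and leaving any vertex set differ by at most $12$. Let $X_i$ be the set of vertices reachable from $u$ in at most $i$ steps, and suppose $k_i=|X_{i+1}\setminus X_i|\ge1$. At most $6k_i$ edges leave $X_i$, so its edge boundary has size at most $12k_i+12\le24k_i$. The isoperimetric inequality for the subdivided octahedron gives $k_i=\Omega\bigl(\min(|X_i|,n-|X_i|)^{1/2}\bigr)$. Hence the sets $X_i$ stop growing after $O(\sqrt n)$ steps.

Each valid orientation therefore arises from $e^{O(\sqrt n)}$ Eulerian ones. Proposition~\ref{prop:tri} completes the proof.
\end{proof}

\section{Conclusions and future work}\label{sec:conc}

The maximal number of complex embeddings of a Laman graph is $3^{n-o(n)}$. In higher dimensions the base is now known up to a factor that is below $1.37$ and tends to $1$ with $d$.

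Several questions remain. The exact value of $\gamma_d$ is open for $d\ge3$, and Theorem~\ref{thm:three} indicates that short cycles matter there. On $S^2$ the base lies between $3$ and $3.42$. Finally, our upper bounds apply to real embeddings but our lower bounds do not, so it is open whether the base $3$ can be attained in $\RR^2$.

\end{document}
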